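\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
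\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sst}{{\mathrm{sst}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Stable topology of Uhlenbeck-Donaldson and Gieseker spaces]{The stable topology of Uhlenbeck-Donaldson and Gieseker moduli spaces on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type, in the limit of large charge, of the Uhlenbeck-Donaldson space of irreducible ideal instantons of rank $r$ and fixed determinant on a projective manifold $X$ of any dimension $n\ge2$. It fibres over $K(\Z/r,2)$, and the fibre is Lawson's group of algebraic cycles of codimension two. We also show that the moduli stacks of stable sheaves of any fixed rank converge, along sequences of rapidly growing discriminant, to the semi-topological K-theory of $X$, and that their naive $\A^1$-homotopy groups converge to Quillen's K-groups. For vector bundles the first statement holds in degrees at most $2(r-n)$. In this range the stable Atiyah-Jones conjecture is therefore true on flag and toric manifolds. It is false on Calabi-Yau manifolds of dimension at least three.
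\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a polarized complex projective manifold of dimension $n\ge2$. The $\mu$-stable bundles on $X$ are those which carry an irreducible Hermitian-Yang-Mills connection, or instanton. Their moduli space can be completed in two ways. The Gieseker compactification adds torsion-free sheaves. The Uhlenbeck-Donaldson compactification adds ideal instantons, that is, pairs $(F,Z)$ consisting of a polystable reflexive sheaf and an effective cycle of codimension two. The second space was brought into algebraic geometry by Li \cite{Li} for surfaces, by Bruzzo, Markushevich and Tikhomirov \cite{BMT} for framed sheaves on surfaces, and by Greb, Sibley, Toma and Wentworth \cite{GSTW} in higher dimension. In each case the points of the space are known, and one would like to know its topology.

On a four-manifold the guiding principle is due to Atiyah and Jones \cite{AJ}: as the charge grows, the instantons should acquire the topology of the space of all connections modulo gauge. Taubes \cite{Ta} proved this in the direct limit, and we refer to such a statement as the stable Atiyah-Jones conjecture. On $S^4$ the conjecture holds at finite charge \cite{BHMM}. Coskun and Woolf \cite{CW} formulated a counterpart for the Gieseker spaces of a surface, predicting a limit which depends neither on the rank nor on the polarization. When $n\ge3$ no gluing theory of this generality is available, and the moduli spaces remain reducible and obstructed however large the charge is.

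In this paper we compute the limits of the three moduli spaces, in fixed rank and in every dimension. Our first main result, Theorem \ref{thmU}, concerns the space $U$ of pairs $(F,Z)$ with $F$ stable of rank $r\ge2$ and fixed determinant. Let $U_\infty$ be its limit under addition of cycles. We show that there is a homotopy fibre sequence
\[
\cZ^2(X)\longrightarrow U_\infty\longrightarrow K(\Z/r,2),
\]
where $\cZ^2(X)$ is the group completion of the Chow monoid of cycles of codimension two. Thus, apart from one cyclic group of order $r$, the homotopy groups of $U_\infty$ are the Lawson homology groups of $X$ \cite{Law,Fr}. On a surface these are the groups $H_i(X,\Z)$, so that the result is a nonabelian Dold-Thom theorem. To our knowledge it is new also in that case. The main step is to prove that the stack of stable bundles defined outside codimension two is contractible (Theorem \ref{contr}).

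The second main result, Theorem \ref{thmK}, concerns the moduli stacks $\cM(v)$ of stable, or Gieseker semistable, sheaves with numerical class $v$ of rank $r$. Taubes' gluing is replaced by the passage from $E$ to the cokernel of a general morphism $\cO_X(-b)\to E\oplus\cO_X$. This keeps the rank and increases the discriminant. If $v_0,v_1,\dots$ are the classes obtained from a sufficiently fast growing sequence of integers $b$, we prove that
\[
\colim_j\ \pi_i\,\cM(v_j)\ \simeq\ K_i^{\sst}(X),\qquad i\ge1,
\]
where $K_i^\sst$ is the semi-topological K-theory of Friedlander and Walker \cite{FW1}. This holds for all $i$ in the case of torsion-free sheaves of any rank, and in the case of reflexive sheaves when $n\ge3$ and $r\ge2$. For vector bundles it holds for $i\le 2(r-n)$. In that range the stable Atiyah-Jones conjecture is thereby reduced to the comparison between semi-topological and topological K-theory, and it is true for some manifolds and false for others (Corollary \ref{AJ}). The same proof, with algebraic simplices in place of topological ones, recovers Quillen's groups $K_i(X)$ from the stacks $\cM(v_j)$ over any algebraically closed field. The geometric input is an estimate for the codimension of the set of morphisms with unstable cokernel (Proposition \ref{stabcoker}).

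The relation between holomorphic bundles and semi-topological K-theory goes back to Friedlander and Walker \cite{FW1} and to Cohen and Lima-Filho \cite{CL}, who also found Hodge-theoretic obstructions to its agreement with topological K-theory. They use all bundles of all ranks, without stability, and pass to the group completion. Limits of instanton spaces and of their completions as the rank grows were computed on some four-manifolds in \cite{BrS,Sa}. Our use of general position is modelled on the work of Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY} on the Hilbert scheme of points of $\A^\infty$. Bundles defined outside codimension two were used by Baranovsky \cite{Bar} to describe the Uhlenbeck space as a functor, and Theorem \ref{contr} was suggested by Gaitsgory's contractibility theorem for spaces of rational maps \cite{Ga}.

\section{A homotopy type for moduli stacks}\label{htpy}

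Let $X$ be a smooth connected projective variety of dimension $n\ge2$ over an algebraically closed field $\Bbbk$, with a very ample divisor $H$. Degrees and stability refer to $H$, and $\cO(1)=\cO_X(H)$. Points are closed points. Colimits of spaces are homotopy colimits, and an equivalence is a weak homotopy equivalence. A map is $N$-connected if its homotopy fibres are $(N-1)$-connected; it then induces an equivalence of the Postnikov truncations $\tau_{\le N-1}$.

By a \emph{presheaf} we mean a presheaf of spaces on the category of affine $\Bbbk$-schemes of finite type. Schemes and moduli stacks are examples. We use two simplicial $\Bbbk$-algebras $R_\bullet$. In the \emph{topological case} $\Bbbk=\C$, and $R_d$ is the ring of continuous complex functions on the $d$-simplex. In the \emph{algebraic case} $R_d=\Bbbk[t_0,\dots,t_d]/(\sum t_i-1)$. The homotopy type of a presheaf $\cY$ is
\[
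|\cY|=\colim_{[d]\in\Delta^{op}}\cY(R_d),
\]
where $\cY$ is extended to all algebras by filtered colimits. This functor preserves colimits and finite products, and $|\A^1|$ is contractible, so that $\A^1$-homotopies give homotopies. In the topological case $|T|$ is the singular complex of $T(\C)$ for an affine scheme $T$, and $|\cY|$ is the usual topological realization. We say that a morphism of presheaves is $N$-connected, or an equivalence, if its realization is.

We shall use three standard facts.

\smallskip\noindent\emph{Fibres.} A morphism $\cY'\to\cY$ is $N$-connected if $\cY'\times_\cY T\to T$ is so for every affine $T\to\cY$. Indeed, it is the colimit of these morphisms, and $N$-connected maps are closed under colimits.

\smallskip\noindent\emph{Descent} (topological case). The \v Cech nerve of an open covering, or of a proper surjection of locally compact semialgebraic sets, has the homotopy type of the base; see \cite{DI} and \cite[\S3.4]{Bl}. The $h$-topology is generated by Zariski coverings and proper surjections. Hence a morphism of presheaves of truncated spaces which becomes invertible after $h$-sheafification is an equivalence, and $|Y|\simeq Y(\C)$ for every variety $Y$.

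\smallskip\noindent\emph{Group completion.} Let $M$ be an $E_\infty$-monoid, and $m_1,m_2,\ldots\in M$ a sequence in which each class of $\pi_0M$ that occurs does so infinitely often. Suppose that $\pi_0M$ becomes a group when these classes are inverted, and that the cyclic permutation of $m_j+m_j+m_j$ is homotopic to the identity for all $j$. Then the telescope of the maps $+m_j\colon M\to M$ is the group completion $\Omega BM$ \cite[Prop.~5.1]{BEHKSY}.

\smallskip
All our homotopies come from the following general position lemmas.

\begin{lemma}\label{gp}
Let $\cV\to\cY$ be a vector bundle over a presheaf, and $\cV^\circ\subset\cV$ an open subfunctor whose complement has codimension at least $c\ge1$ in every fibre. Then $\cV^\circ\to\cY$ is $(2c-1)$-connected in the topological case, and $(c-1)$-connected in the algebraic case.
\end{lemma}

\begin{proof}
We may assume that $\cY=T$ is affine. The map $\cV^\circ(\C)\to T(\C)$ is a Serre microfibration, since it is the restriction of a fibration to an open set. Its fibres are $(2c-2)$-connected, so it is $(2c-1)$-connected by \cite[Prop.~2.6]{GRW}.

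In the algebraic case it suffices to check the right lifting property with respect to $\partial\Delta^d\subset\Delta^d$ for $d<c$. Given $\operatorname{Spec}R_d\to T$ and a section of $\cV^\circ$ over the boundary, extend it to a section $s$ of $\cV$. Let $w$ vary in a finite-dimensional space of sections generating $\cV$. At each point off the boundary, the condition $s+t_0\cdots t_d\,w\notin\cV^\circ$ has codimension at least $c>d$ in $w$. So a general $w$ gives a lifting.
\end{proof}

We also need a version for spaces of sections that are not representable.

\begin{lemma}\label{gp2}
In the topological case, let $T$ be affine and let $\Gamma$ be a presheaf of $\cO$-modules on affine $T$-schemes. For each point $t\in T$ let a subset of \emph{good} elements of $\Gamma(t)$ be given, stable under $\C^*$. Assume that every $s\in\Gamma(T')$ is good on a Zariski open subset of $T'$, and let $\Gamma^\circ\subset\Gamma$ consist of the sections which are good everywhere. Suppose there are $c\ge2$ and a finite-dimensional subspace $\Lambda\subset\Gamma(T)$ such that, for all $t$ and all $s\in\Gamma(t)$, the set
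\[
\{w\in\Lambda\mid s+w(t)\text{ is not good}\}
\]
has codimension at least $c$. Then $\Gamma^\circ\to T$ is $(2c-4)$-connected.
\end{lemma}

\begin{proof}
Let $\Lambda^\circ\subset T\times\Lambda$ be the good locus and $g\colon\Lambda^\circ\to\Gamma^\circ$ the natural map. Let $\Gamma'\subset\Gamma^\circ\times\Lambda$ consist of the pairs $(s,w)$ such that $xs+yw$ is everywhere good for all $(x:y)\in\PP^1$. This condition is open because $\PP^1$ is proper, and for a given $s$ it fails in codimension at least $c-1$. By Lemma \ref{gp}, the projections $\Lambda^\circ\to T$ and $\Gamma'\to\Gamma^\circ$ become equivalences after applying $\tau_{\le 2c-4}$. The first provides a left inverse to the truncation of $g$. The second factors through $g$ up to the homotopy $(1-x)s+xw$, and so provides a right inverse. Hence $g$, and therefore $\Gamma^\circ\to T$, is an equivalence on these truncations.
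\end{proof}

The proof of the next lemma follows an argument of Poonen \cite{Po}.

\begin{lemma}\label{zeros}
Let $V$ be a vector bundle of rank $\rho$ on an open set $\Omega\subset X$, generated by sections $e_1,\dots,e_N$. Let $m\ge0$ and $s_0\in H^0(\Omega,V(m))$. The tuples $(f_i)\in H^0(X,\cO(m))^N$ for which the zero locus of $s_0+\sum f_ie_i$ has dimension greater than $\max(n-\rho,0)$ form a constructible set of codimension at least $m+1$.
\end{lemma}

\begin{proof}
After passing to a finite open covering we may assume that $e_1,\dots,e_\rho$ is a basis. Fix the $f_i$ with $i>\rho$. The section then has components $u_i+f_i$, $1\le i\le\rho$, with $u_i$ fixed. Let $Y_i\subset\Omega$ be the zero locus of the first $i$ components. For a tuple as in the statement, take the first $i$ with $\dim Y_i>\max(n-i,0)$. Then $u_i+f_i$ vanishes on a component of $Y_{i-1}$ of positive dimension. The restriction of $H^0(X,\cO(m))$ to such a component has rank at least $m+1$, since $H$ is very ample. So, for given $f_1,\dots,f_{i-1}$, the form $f_i$ lies in a finite union of affine subspaces of codimension at least $m+1$.
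\end{proof}

\section{Stable bundles defined outside codimension two}\label{codim2}

In this section and the next we are in the topological case. We fix a rank $r\ge2$ and a line bundle $L$ on $X$. Presheaves are described on reduced affine schemes $T$; their value on an arbitrary $T$ is by definition their value on $T_{\rm red}$.

An open subset $W\subset T\times X$ is \emph{large} if its complement has codimension at least two in every fibre $\{t\}\times X$.

\begin{defin}
The objects of the groupoid $\cB_L(T)$ are the vector bundles $F$ of rank $r$ on large open subsets of $T\times X$, equipped with an isomorphism $\det F\simeq L$. Its morphisms are the isomorphisms over smaller large open subsets which respect the determinants. For $t\in T$ we write $F_t$ for the reflexive sheaf on $X$ which extends the restriction of $F$ to the fibre over $t$.
\end{defin}

For a torsion-free sheaf $E$ of rank $r$ on $X$, set
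\[
\varepsilon(E)=\max\{\,r\deg G-\rk G\cdot\deg E\mid G\subset E,\ 0<\rk G<r\,\}.
\]
One has $\varepsilon(E^\vee)=\varepsilon(E)$, and $E$ is $\mu$-stable if and only if $\varepsilon(E)<0$. Let $\cB_L^m\subset\cB_L$ be defined by the condition that $\varepsilon(F_t)<m$ for all $t$. In particular $\cB_L^0$ is the presheaf of stable objects.

\begin{lemma}\label{model}
Locally in the $h$-topology on $T$, every $F\in\cB_L(T)$ extends to a flat family of torsion-free sheaves on $X$.
\end{lemma}

\begin{proof}
We may assume $T$ irreducible. A coherent extension of $F^\vee$ is a quotient of some $\cO(-a)^N$, so $F$ is a subbundle of $\cO(a)^N$ on its domain $W$. Extend it to a coherent subsheaf on $T\times X$. The quotient is flat over a dense open subset of $T$ and defines a rational map from $T$ to a Quot scheme. Replacing $T$ with the closure of its graph, and then with affine open subsets, we get a flat quotient of $\cO(a)^N$. Its kernel $E$ is flat and has torsion-free fibres. On $W$ the quotients $\cO(a)^N/E$ and $\cO(a)^N/F$ are both flat over the reduced scheme $T$. They agree over a dense open subset of $T$, so they are equal.
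\end{proof}

It follows that the sheaves $F_t$ form a bounded family, so that $\cB_L=\bigcup_m\cB_L^m$. It also follows that the condition $\varepsilon(F_t)<m$ is open in $T$, because this is true in flat families (by the proof of \cite[Prop.~2.3.1]{HL}) and $h$-coverings are topological quotient maps.

\begin{prop}\label{all}
The space $|\cB_L|$ is contractible.
\end{prop}

\begin{proof}
Let $\cB_{(a)}\subset\cB_L$ consist of those $F$ for which $F(a)$ is generated by finitely many sections on a large open set. The presheaf $\cB_L$ is nonempty and is the increasing union of the $\cB_{(a)}$. For $b>a$, let $\cB_{(a,b)}$ classify objects $F$ of $\cB_{(a)}$ together with a morphism $s\colon\cO(-b)^{r-1}\to F$ which is a subbundle on a large open set.

We claim that $\cB_{(a,b)}\to\cB_{(a)}$ is $(2(b-a)-2)$-connected. Fix $F\in\cB_{(a)}(T)$ and generators $e_i$ of $F(a)$. Let $\Gamma(T')$ be the module of morphisms $\cO(-b)^{r-1}\to F$ defined on some large open subset of $T'\times X$. Call an element of $\Gamma(t)$ good if it degenerates in codimension at least two. This is an open condition: the union of the degeneracy locus and the complement of the domain is closed in $T'\times X$, and its fibre dimension is upper semicontinuous. Let $\Lambda$ consist of the morphisms whose columns have the form $\sum f_ie_i$ with $f_i\in H^0(X,\cO(b-a))$. We apply Lemma \ref{zeros} to each column in turn, viewed as a section of the quotient by the preceding columns, a bundle of rank at least two on a large open set. This shows that the hypothesis of Lemma \ref{gp2} holds with $c=b-a+1$, and the claim follows.

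For $(F,s)\in\cB_{(a,b)}(T)$, the determinant identifies the cokernel of $s$, and on a large open set we have an extension
\[
0\to\cO(-b)^{r-1}\to F\to L((r-1)b)\to0 .
\]
Pushing it out along multiplication by $x\in\A^1$ gives a homotopy from $\cB_{(a,b)}\to\cB_L$ to the constant map with value $\cO(-b)^{r-1}\oplus L((r-1)b)$. Since $b$ is arbitrarily large, every map from a finite complex to $|\cB_{(a)}|$ is null-homotopic in $|\cB_L|$.
\end{proof}

This contraction leaves the stable locus. To return to it we use elementary transformations along a divisor, as in Maruyama's construction of stable bundles \cite{Mar}. Let $D\subset X$ be a smooth connected divisor of degree $\delta$. A \emph{modification} of $F\in\cB_L(T)$ is the kernel $F'\in\cB_{L(-D)}(T)$ of a surjection from $F$ onto a line bundle on $T\times D$, everything being defined on a large open set.

\begin{lemma}\label{hecke}
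Let $F\in\cB_L^\delta(T)$ and $m\ge0$. Let $\cY\to T$ be the presheaf of the modifications $F'\subset F$ which belong to $\cB^m_{L(-D)}$. Then $\cY\to T$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\cK(T')$ be the ring of functions defined on some open subset of $T'\times D$ that meets every fibre, and $\Gamma(T')$ the module of linear forms on $F|_{T'\times D}$ defined on such an open set. Call $\lambda\in\Gamma(t)$ good if it is nonzero and the corresponding modification $F'_t$ of $F_t$ has $\varepsilon(F_t')<m$. This is an open condition. The group $\cK^\times$ acts freely on $\Gamma^\circ$, and $\Gamma^\circ/\cK^\times\to\cY$ is injective and Zariski locally surjective. Lemma \ref{gp2}, applied to $\cK$ with the nonzero elements as good ones, shows that $|\cK^\times|$ is contractible. So it suffices to verify the hypothesis of that lemma for $\Gamma$ and arbitrarily large $c$.

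Let $0\ne\lambda\in\Gamma(t)$, let $G'\subset F'_t$ have rank $\rho$ with $0<\rho<r$, and let $G$ be its saturation in $F_t$. We have $\deg F'_t=\deg F_t-\delta$. If $\lambda|_G\neq0$, then $\deg G'\le\deg G-\delta$, and
\[
r\deg G'-\rho\deg F'_t\le\varepsilon(F_t)-(r-\rho)\delta<0 .
\]
Hence a form $\lambda$ which is not good vanishes on a nonzero saturated subsheaf $G\subset F_t$ with $r\deg G-\rk G\cdot\deg F_t\ge-r\delta$; for $\lambda=0$ we take $G=F_t$. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, these $G$ are parametrized by schemes of finite type whose dimension is at most a constant $N_0$ independent of $t$.

Embed $F$ as a subbundle of $\cO(a)^N$, and trivialize $\cO(a)$ at the generic point of $D$. The components of the embedding give $\lambda_1,\dots,\lambda_N\in\Gamma(T)$, and one of them is nonzero on any given nonzero saturated $G$. Choose a subspace $\Lambda_0\subset\C(D)$ of dimension $c+N_0$ and put $\Lambda=\sum\Lambda_0\lambda_i$. For given $s\in\Gamma(t)$ and $G$, the condition $(s+w(t))|_G=0$ defines a subset of $\Lambda$ which is empty or an affine subspace of codimension at least $c+N_0$. The union of these sets over all $G$ has codimension at least $c$.
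\end{proof}

\begin{thm}\label{contr}
The space $|\cB_L^0|$ is contractible.
\end{thm}

\begin{proof}
Fix $m\ge0$ and choose $D$ with $\delta>m$. For $k\in\{0,m\}$ let $\cH^k$ be the presheaf of modifications $F'\subset F$ with $F\in\cB_L^k$ and $F'\in\cB^0_{L(-D)}$. By Lemma \ref{hecke}, the projection $\cH^k\to\cB_L^k$ is an equivalence. Now $F'$ is a modification of $F$ if and only if $F^\vee$ is a modification of $F'^\vee$, and $\varepsilon$ is invariant under duality. So the same lemma shows that $\cH^k\to\cB^0_{L(-D)}$ is an equivalence. It follows that the inclusion $\cH^0\subset\cH^m$ is an equivalence, and then so is $\cB_L^0\subset\cB_L^m$. We let $m$ tend to infinity and apply Proposition \ref{all}.
\end{proof}

\section{The stable topology of the Uhlenbeck-Donaldson compactification}

\subsection{Construction of $U_\infty$}
Let $\Chow=\coprod_d\Chow_d$ be the disjoint union of the Chow varieties of effective cycles of codimension two and degree $d$ on $X$. It is a commutative topological monoid. Its group completion $\cZ^2(X)=\Omega B\Chow$ has as homotopy groups the Lawson homology groups \cite{Law,Fr}
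\[
\pi_i\,\cZ^2(X)=L_{n-2}H_{2n-4+i}(X).
\]
For $i=0$ this is the group of cycles of codimension two modulo algebraic equivalence.

For a torsion-free sheaf $E$, let $\cyc(E)$ be the cycle of codimension two associated with $E^{\vee\vee}/E$. Then $c_2(E)=c_2(E^{\vee\vee})+\cyc(E)$.

Let $U_e$ be the set of pairs $(F,Z)$, where $F$ is the isomorphism class of a $\mu$-stable reflexive sheaf of rank $r$ and determinant $L$, $Z\in\Chow$, and the charge $(c_2(F)+Z)\cdot H^{n-2}$ equals $e$. By the theorem of Bando and Siu \cite{BS}, these are the irreducible ideal instantons of charge $e$. The sheaves $F$ which occur form a bounded family \cite[Thm.~4.4]{Lan}, so they have finitely many numerical classes $w$. Let $M(w)$ be the reduced moduli space of $\mu$-stable torsion-free sheaves of class $w$ and determinant $L$. There is a surjection
\[
\gamma\colon P_e=\coprod_w M(w)\times\Chow_{e-c_2(w)\cdot H^{n-2}}\longrightarrow U_e,\qquad
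\gamma(E,Z)=(E^{\vee\vee},\cyc(E)+Z).
\]

\begin{defin}
We give $U_e$ the quotient of the analytic topology of $P_e$, and call $U=\coprod_eU_e$ the \emph{Uhlenbeck-Donaldson space}. Let $Z_1,Z_2,\dots$ be any sequence of effective cycles that meets each connected component of $\Chow$ infinitely often. We denote by $U_\infty$ the mapping telescope of
\[
U\xrightarrow{+Z_1}U\xrightarrow{+Z_2}U\longrightarrow\cdots
\]
\end{defin}

To control this topology we need two lemmas.

\begin{lemma}\label{rigid}
Let $F\in\cB^0_L(T)$ and $F'\in\cB_L(T)$. Assume that all the $F'_t$ are $\mu$-semistable, and that $F_t\simeq F'_t$ for $t$ in a dense open subset of $T$. Then $F\simeq F'$ locally in the $h$-topology.
\end{lemma}

\begin{proof}
Assume $T$ irreducible, and choose on a large open set a surjection $\cO(-a)^N\to F$ and a subbundle embedding $F'\subset\cO(a)^N$. Over a smooth dense open subset of $T$, the sheaves $F_t$ and $F'_t$ form flat families and the formation of $\Hom(F_t,F'_t)$ commutes with base change. So there we find a fibrewise nonzero morphism $F\to F'$. It defines a rational map from $T$ to the space of lines in $\Hom_X(\cO(-a)^N,\cO(a)^N)$. After passing to the closure of the graph and localizing, we obtain a matrix $\psi$ on $T\times X$ which is nonzero on every fibre. It factors through a morphism $F\to F'$, since it does so over a dense open subset of $T$.

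Each $\psi_t$ is a nonzero morphism from a stable sheaf to a semistable sheaf of the same rank and slope, so it is injective. Therefore $\det\psi$ is a nonzero constant on each fibre, that is, a unit on $T$. Dividing $\psi$ by an $r$-th root of this unit, on an \'etale covering, gives an isomorphism in $\cB_L$.
\end{proof}

\begin{lemma}\label{cycles}
Let $E$ and $E'$ be flat families of torsion-free sheaves over $T$ which are isomorphic on a large open set. Locally in the $h$-topology there are morphisms $A,A'\colon T\to\Chow$ such that $\cyc(E_t)+A_t=\cyc(E'_t)+A'_t$ for all $t$.
\end{lemma}

\begin{proof}
Suppose first that $T$ is a smooth curve. Then $E$ and $E'$ have the same reflexive hull $\widehat E$ on $T\times X$. It is flat over $T$, has torsion-free fibres, and agrees with $E$ on a large open set. Each $E_t\to\widehat E_t$ is injective, so $\widehat E/E$ is flat, and the cycles of its fibres define a morphism $A'\colon T\to\Chow$. We have $\cyc(E_t)=\cyc(\widehat E_t)+A'_t$. In the same way $\cyc(E'_t)=\cyc(\widehat E_t)+A_t$, which settles this case.

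Now let $T$ be irreducible. By generic flatness, $A=\cyc(E')$ and $A'=\cyc(E)$ are morphisms on a dense open subset $T^\circ$. After a proper birational modification they extend to $T$. Any point of $T$ lies in the image of a smooth connected curve which meets $T^\circ$. On that curve $\cyc(E)+B=\cyc(E')+B'$ for some morphisms $B,B'$. The equality $A+B'=A'+B$ holds generically on the curve, hence everywhere on it, and this gives the required identity.
\end{proof}

Let $\cU(T)$ be the set of maps $T(\C)\to U$ of the form
\[
u(t)=(E_t^{\vee\vee},\ \cyc(E_t)+Z_t),
\]
where $E$ is a flat family of $\mu$-stable torsion-free sheaves with $\det E\simeq L$, and $Z\colon T\to\Chow$ is a morphism.

\begin{prop}\label{realU}
Each $U_e$ is a locally compact semialgebraic set, and $\gamma$ is proper. The maps in $\cU(T)$ are continuous, and the induced map $|\cU|\to U$ is an equivalence.
\end{prop}

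\begin{proof}
Let $u\in\cU(T)$ be given by $(E,Z)$ and have charge $e$. Consider
\[
Y_u=\{(t,p)\in T\times P_e\mid u(t)=\gamma(p)\}.
\]
This set is constructible: after stratifying both factors, the double duals form flat families and the cycles define morphisms to $\Chow$. Let $\overline P_e\supset P_e$ be the projective variety obtained by replacing each $M(w)$ with the moduli space of Gieseker semistable sheaves. We claim that $Y_u$ is closed in $T\times\overline P_e$.

A point of the closure is the image of $0$ under a morphism from a smooth pointed curve $(B,0)$ which sends $B\setminus\{0\}$ into $Y_u$. After a finite covering and shrinking, $B\to\overline P_e$ is induced by a flat family $E'$ of semistable sheaves with determinant $L$ and a morphism $Z'\colon B\to\Chow$. Near $0$, any $h$-covering of $B$ is refined by a smooth pointed curve. So by Lemma \ref{rigid} we may assume that $E$ and $E'$ agree on a large open set. In particular $E'_0$ is $\mu$-stable and has the same double dual as $E_0$. By Lemma \ref{cycles} we may also assume that $\cyc(E)+Z-\cyc(E')-Z'$ is the difference of two morphisms $B\to\Chow$. It vanishes off $0$, hence also at $0$. The claim follows, and $Y_u\to T$ is a proper surjection.

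Universal families exist \'etale locally on $P_e$. Therefore $P_e\times_{U_e}P_e$ is a closed subvariety of $P_e\times P_e$, proper over $P_e$. By \cite{Bru}, the quotient of a semialgebraic set by a closed proper semialgebraic equivalence relation is semialgebraic, and the quotient map is proper. This proves the first assertion. The map $u$ is continuous because its pullback to $Y_u$ is.

Finally, the coverings $Y_u\to T$ show that $\coprod P_e$ maps epimorphically to the $h$-sheafification of $\cU$. The terms of the \v Cech nerve of this map are $h$-locally represented by the varieties $P_e\times_{U_e}\dots\times_{U_e}P_e$. By descent, both $|\cU|$ and $U$ are equivalent to the realization of this simplicial variety.
\end{proof}

\begin{rema}
Suppose that there are no strictly $\mu$-semistable sheaves of rank $r$ and determinant $L$, for instance because $r$ and $\deg L$ are coprime. Then $U_e$ is compact. For $n=2$ it is homeomorphic to the space $M^{\mu ss}$ of \cite[\S8.2]{HL}, since both are quotients of the Gieseker space by the same relation. For the same reason, in any dimension the gauge-theoretic compactification of \cite{GSTW} is the closure in $U_e$ of the smooth instantons on a given topological bundle.
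\end{rema}

\subsection{Description of $U_\infty$}

\begin{thm}\label{thmU}
Let $X$ be a polarized complex projective manifold of dimension $n\ge2$, let $r\ge2$, and let $L$ be any line bundle. There is a homotopy fibre sequence
\[
\cZ^2(X)\longrightarrow U_\infty\longrightarrow K(\Z/r,2),
\]
whose first map is induced by $Z\mapsto(F_0,Z)$ for any fixed $F_0$. In particular
\[
\pi_i(U_\infty)\simeq L_{n-2}H_{2n-4+i}(X)\qquad\text{for } i\ne1,2,
\]
and there is an exact sequence
\[
0\to L_{n-2}H_{2n-2}(X)\to\pi_2(U_\infty)\to\Z/r\to L_{n-2}H_{2n-3}(X)\to\pi_1(U_\infty)\to0 .
\]
\end{thm}

\begin{proof}
Let $\cC(T)$ be the monoid of morphisms $T\to\Chow$ and $\cC^+(T)$ its Grothendieck group. The monoid $\cC(T)$ is commutative and cancellative, so $B\cC(T)\simeq B\cC^+(T)$. Since $|\cC|\simeq\Chow$ by descent, we get $|\cC^+|\simeq\cZ^2(X)$.

Let $\cU^+(T)$ be the set of maps $u-A$, with $u\in\cU(T)$ and $A\in\cC(T)$. They take values in pairs $(F,Z)$ with $Z$ not necessarily effective. The set $\cC^+(T)$ is a filtered union of free $\cC(T)$-sets of rank one, so $\cU^+$ is the bar construction $B(\cU,\cC,\cC^+)$. Realization preserves colimits and products, hence
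\[
|\cU^+|\simeq B(|\cU|,|\cC|,|\cC^+|).
\]
The monoid $|\cC|$ is strictly commutative. By group completion, $|\cC^+|$ is equivalent, as a $|\cC|$-space, to the telescope of the maps $+Z_j$ on $|\cC|$. Together with Proposition \ref{realU} this gives $|\cU^+|\simeq U_\infty$.

The group $\cC^+$ acts freely on $\cU^+$, so there is a principal fibration
\[
|\cC^+|\longrightarrow|\cU^+|\longrightarrow|\cU^+/\cC^+| .
\]
It remains to identify its base. Let $\cQ(T)$ be the set of maps $t\mapsto[F_t]$, with values in isomorphism classes of sheaves, which come from some $F\in\cB_L^0(T)$. Forgetting the cycle defines a morphism $\cU^+/\cC^+\to\cQ$. In the $h$-topology it is locally surjective by Lemma \ref{model}, and locally injective by Lemmas \ref{rigid} and \ref{cycles}. So it is an equivalence.

By Lemma \ref{rigid} again, two objects of $\cB_L^0(T)$ with the same image in $\cQ(T)$ are locally isomorphic. By stability their automorphisms are the locally constant $r$-th roots of unity. Thus $\cQ$ is, $h$-locally, the homotopy quotient of $\cB_L^0$ by the action of $B\mu_r$ given by scalar automorphisms. Since $|\cB^0_L|$ is contractible by Theorem \ref{contr}, we conclude that $|\cQ|\simeq BB\mu_r=K(\Z/r,2)$.
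\end{proof}

\begin{corol}
The map $\cZ^2(X)\to U_\infty$ is an isomorphism on homology with coefficients in $\Z[1/r]$. If $X$ is a surface, then $\pi_i(U_\infty)\simeq H_i(X,\Z)$ for $i\neq1,2$, and the rational cohomology of each component of $U_\infty$ is the free graded commutative algebra on $\bigoplus_{i>0}H^i(X,\QQ)$.
\end{corol}

\begin{proof}
The space $K(\Z/r,2)$ is simply connected and $\Z[1/r]$-acyclic. For a surface, $\cZ^2(X)$ is the group of zero-cycles, and the Dold-Thom theorem applies.
\end{proof}

\section{The stable topology of the Gieseker and instanton moduli spaces}

In this section we treat the topological and the algebraic case together. We fix a rank $r$ and one of the following three \emph{types} of sheaves:
\begin{enumerate}
\item[(a)] torsion-free sheaves, where $r\ge1$;
\item[(b)] reflexive sheaves, where $n\ge3$ and $r\ge2$;
\item[(c)] locally free sheaves, where $r\ge n$.
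\end{enumerate}
Each type is an open condition in flat families and is preserved by extensions.

\subsection{A family of stable cokernels}
A section $s\in H^0(V(b))$ is regarded as a morphism $\cO(-b)\to V$.

\begin{lemma}\label{type}
Let $V$ be a sheaf of the given type and of rank at least $r+1$, with $V(a)$ globally generated, and let $b\ge a$. Consider the nonzero $s\in H^0(V(b))$ whose cokernel has the given type. The complement of this set has codimension at least $b-a+1$ in cases {\rm(a)} and {\rm(b)}, and at least $r+1-n$ in case {\rm(c)}.
\end{lemma}

\begin{proof}
In case (c), vanishing at a given point imposes $\rk V$ conditions on $s$. In cases (a) and (b), $V$ is locally free outside codimension two and three respectively. By Lemma \ref{zeros} the same holds for $\coker s$, except for a set of sections of codimension at least $b-a+1$. At the generic point of a subvariety of codimension $k$ we have $\operatorname{depth}(\coker s)\ge\min(\operatorname{depth}V,k-1)$. So $\coker s$ is then torsion-free, respectively reflexive.
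\end{proof}

The dimension count in the next proof is of the kind used by Popa and Roth \cite{PR} for Quot schemes on curves. It is essential for us that the bound on $b$ be linear in $a$ and $\deg V$.

\begin{prop}\label{stabcoker}
For every $c\ge1$ there is a constant $\lambda=\lambda(X,H,r,c)$ with the following property. Let $V$ be torsion-free of rank $r+1$, with $V(a)$ globally generated for some $a\ge0$, and let
\[
b\ge\lambda\,(1+a+|\deg V|).
\]
Then the nonzero $s\in H^0(V(b))$ whose cokernel is torsion-free but not $\mu$-stable form a set of codimension at least $c$.
\end{prop}

\begin{proof}
We may assume $r\ge2$. Replacing $V$ with $V(a)$ and $b$ with $b-a$, which only affects $\lambda$, we may also assume $a=0$. Fix $k$ so that a smooth complete intersection of $n-1$ members of $|kH|$ has genus $g\ge c+1$. Choose such a curve $C$ inside the locus where $V$ is locally free. Put $V_C=V|_C$, $\delta=\deg V_C=k^{n-1}\deg V$ and $\beta=\deg\cO_C(b)=bk^{n-1}H^n$. Each lower bound on $\beta$ used below is linear in $\delta$, with coefficients that do not depend on $V$. So all of them hold for a suitable $\lambda$.

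Since $V_C$ is globally generated, its quotients have nonnegative degree and its subsheaves have degree at most $\delta$. Consequently, if
\begin{equation}\label{KQ}
0\to K\to V_C\to Q\to0
\end{equation}
is an exact sequence of bundles with $\deg Q=q$, then every quotient of $K$ has degree at least $-q$, and every subsheaf of $Q$ has degree at most $q$.

\emph{Restriction to $C$.} Choose a surjection $\cO^N\to V$. Every quotient of the kernel of $\cO_C^N\to V_C$ has degree at least $-\delta$. By Serre duality, $H^0(\cO_C(b))^N\to H^0(V_C(b))$ is onto when $\beta>\delta+2g-2$. By the Koszul resolution, $H^0(\cO_X(b))\to H^0(\cO_C(b))$ is onto when $b$ exceeds a constant depending on $k$. So $H^0(V(b))\to H^0(V_C(b))$ is onto, and we can compute codimensions on $C$.

Suppose that $\coker s$ is torsion-free and not $\mu$-stable. Then $s$ maps to zero in a torsion-free quotient of $V$ of some rank $\rho$, $0<\rho<r$, and of degree at most $\rho(\deg V+bH^n)/r$. Restrict this quotient to a general deformation of $C$, and specialize to $C$ using the properness of the relative Quot scheme. Dividing the limit by its torsion, we obtain a sequence \eqref{KQ} with
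\begin{equation}\label{bad}
s|_C\in H^0(K(b)),\qquad \rk Q=\rho,\qquad 0\le q\le\rho(\delta+\beta)/r .
\end{equation}
There are finitely many pairs $(\rho,q)$. We distinguish two cases.

\emph{First case: $\Ext^1(V_C,Q)=0$.} Then $\Ext^1(K,Q)=0$, so the Quot scheme has dimension
\[
\chi(K,Q)=(r+1)q-\rho\delta-\rho(r+1-\rho)(g-1)
\]
at $Q$. By \eqref{bad} we have $\beta-q\ge\beta/r-\delta$, which we may assume to be greater than $2g-2$. Hence $H^1(K(b))=H^1(V_C(b))=0$, and $H^0(K(b))$ has codimension $\chi(Q(b))=q+\rho\beta-\rho(g-1)$ in $H^0(V_C(b))$. The sections arising in this case have codimension at least
\[
\chi(Q(b))-\chi(K,Q)=\rho(\delta+\beta)-rq+\rho(r-\rho)(g-1)\ge g-1\ge c .
\]

\emph{Second case: $\Ext^1(V_C,Q)\ne0$.} There is a nonzero morphism $Q\to V_C\otimes\omega_C$. Replace $Q$ with its image. We get a new sequence \eqref{KQ} with $Q\neq0$, with $s|_C\in H^0(K(b))$, and with $q\le q_0:=\delta+2rg$. A nonzero morphism $K\to Q$ cannot vanish at $2q_0+1$ points, because its image would have degree both at least $-q$ and at most $q-2q_0-1$. So these quotients depend on at most $(r+1)^2(2q_0+1)$ parameters. Some section of $V_C$ does not lie in $K$, and its multiples show that $H^0(K(b))$ has codimension at least $h^0(\cO_C(b))\ge\beta+1-g$. The sections arising in this case have codimension at least
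\[
\beta+1-g-(r+1)^2(2q_0+1),
\]
which we may assume to be at least $c$.
\end{proof}

\subsection{A model for K-theory}
Let $\bK(X)$ be the realization of the presheaf which assigns to $T$ the K-theory space of vector bundles on $T\times X$. In the topological case this is the semi-topological K-theory space \cite{FW1}, so $\pi_i\bK(X)=K_i^\sst(X)$, and $K_0^\sst(X)$ is the quotient of $K_0(X)$ by algebraic equivalence. In the algebraic case $\pi_i\bK(X)=K_i(X)$, by the homotopy invariance of the K-theory of regular schemes. For $v\in K(X)_{\rm num}$ we denote by $\bK(X)_v$ the union of the components of numerical class $v$.

Let $\cS$ be the stack of all sheaves of the given type, of any rank and with no stability condition, and let $\cS(w)\subset\cS$ be the part of numerical class $w$. The following proposition is a variant of results of Grayson \cite{Gra} and of Friedlander and Walker \cite{FW1}.

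\begin{prop}\label{Kmodel}
Sending $V\in\cS(v+j[\cO])$ to $[V]-j[\cO]$ induces an equivalence
\[
\colim_j|\cS(v+j[\cO])|\simeq\bK(X)_v ,
\]
where the transition maps are $V\mapsto V\oplus\cO$.
\end{prop}

\begin{proof}
The $T$-flat families of sheaves of the given type form an exact category. It contains the vector bundles on $T\times X$. The kernel of a surjection from a vector bundle onto one of its objects is again an object, and the $n$-th syzygies are locally free. By Quillen's resolution theorem its K-theory is that of $T\times X$.

The term $S_d\cS$ of Waldhausen's construction classifies admissible filtrations of length $d$. Taking the associated graded object defines a morphism $S_d\cS\to\cS^d$. It is an equivalence, since the Rees construction is an $\A^1$-homotopy from a filtered object to its associated graded. So $|S_\bullet\cS|$ is the bar construction of the monoid $(|\cS|,\oplus)$. Loop spaces commute with the realization of simplicial connected spaces, hence $\bK(X)\simeq\Omega B|\cS|$.

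The same homotopy shows that exact sequences split in $\pi_0|\cS|$. Every object is a quotient of some $\cO(-m)^N$ with $m\geq0$, and $\cO(-m)$ is a subbundle of a trivial bundle. So $\pi_0|\cS|$ becomes a group when $[\cO]$ is inverted. The cyclic permutation of $\cO^3$ is a product of elementary matrices, and so is $\A^1$-homotopic to the identity. Hence $\Omega B|\cS|$ is the telescope of the map $\oplus\,\cO$.
\end{proof}

\subsection{Description of the limit}
For a numerical class $w$ of rank $r$, let $\cM(w)\subset\cS(w)$ be the open substack of $\mu$-stable sheaves. One may equally take the Gieseker semistable sheaves throughout; the proofs are the same. In either case $\cM(w)$ is of finite type \cite{Lan}.

Fix a class $v$ of rank $r$. For integers $0=b_0<b_1<b_2<\cdots$ put
\[
A_j=\bigoplus_{i=1}^j\cO(-b_i),\qquad v_j=v+j[\cO]-[A_j].
\]

\begin{defin}
The sequence $(b_j)$ is \emph{admissible} if there are positive integers $a_j$ such that $\cO_X$ and all the sheaves in $\cM(v_{j-1})$ are $a_j$-regular, and
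\[
\frac{b_j}{a_j+b_1+\dots+b_{j-1}}\longrightarrow\infty .
\]
\end{defin}

Every sequence that grows fast enough is admissible. The classes $v_j$ have rank $r$ and their discriminants tend to infinity. If $r$ divides all the $b_j$, a twist by a line bundle identifies $\cM(v_j)$ with a moduli stack whose first Chern class is that of $v$.

Let $\cE_j$ be the stack of pairs $(E,s)$, where $E\in\cM(v_{j-1})$ and $s\colon\cO(-b_j)\to E\oplus\cO$ is injective with cokernel in $\cM(v_j)$. It is a correspondence
\[
\cM(v_{j-1})\xleftarrow{\ p_j\ }\cE_j\xrightarrow{\ q_j\ }\cM(v_j).
\]
In rank one this operation is the basic double linkage of Lazarsfeld and Rao \cite{LR}.

\begin{thm}\label{thmK}
Let $(b_j)$ be admissible and let $\ell\ge0$. For locally free sheaves assume that $\ell\le2(r-n)$ in the topological case, and that $\ell<r-n$ in the algebraic case. Write $\tau\cY=\tau_{\le\ell}|\cY|$. For all large $j$ the map $\tau p_j$ is an equivalence, so that $\cE_j$ defines a map $\sigma_j\colon\tau\cM(v_{j-1})\to\tau\cM(v_j)$. The maps $E\mapsto[E]+[A_j]-j[\cO]$ induce an equivalence
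\[
\colim_j\ \tau\cM(v_j)\ \simeq\ \tau_{\le\ell}\,\bK(X)_v .
\]
In particular, for $1\le i\le\ell$ the limit of the groups $\pi_i|\cM(v_j)|$ is $K_i^\sst(X)$ in the topological case and $K_i(X)$ in the algebraic case.
\end{thm}

\begin{proof}
Put $c=\ell+2$ and take $\lambda$ from Proposition \ref{stabcoker}. Since $\deg v_j=\deg v+(b_1+\dots+b_j)H^n$, admissibility gives an $m_0$ such that
\begin{equation}\label{growth}
b_i\ge c+a_i+b_{i-1},\qquad b_i\ge\lambda\,(1+a_i+b_{i-1}+|\deg v_{i-1}|)\qquad\text{for all } i>m_0 .
\end{equation}

\emph{Step 1: a general construction.} Let $m_0\le k<j$. Suppose a stack $\cY$ carries a family of $a$-regular sheaves $V\in\cS(v+j[\cO])$, with $a\ge0$, together with injections $\varphi_0\colon A_k\to V$ whose cokernels have the given type. Let $\Phi\to\cY$ classify the extensions of $\varphi_0$ to injections $\varphi\colon A_j\to V$ such that $V/A_i$ has the given type for $k\le i\le j$, and $V/A_j\in\cM(v_j)$. We claim that $\tau\Phi\to\tau\cY$ is an equivalence if
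\begin{equation}\label{cond}
b_{k+1}\ge a+c,\qquad b_j\ge\lambda\,(1+a+|\deg v_{j-1}|).
\end{equation}

Choose the components of $\varphi$ one at a time. The $i$-th component varies in a vector bundle with fibre $H^0(V(b_i))$. This space surjects onto $H^0((V/A_{i-1})(b_i))$, because $H^1(A_{i-1}(b_i))=0$ by \eqref{growth}. The sheaf $(V/A_{i-1})(a)$ is globally generated, and $V/A_{j-1}$ has rank $r+1$ and degree $\deg v_{j-1}$. We apply Lemma \ref{type} at each step, and also Proposition \ref{stabcoker} at the last one. The forbidden sections form a closed subset of codimension at least $c$ in each fibre, or at least $\min(c,r+1-n)$ in the locally free case. By Lemma \ref{gp} and the hypothesis on $\ell$, each step is $(\ell+1)$-connected. This proves the claim.

The same argument, applied to the sections of $(E\oplus\cO)(b_j)$, shows that $\tau p_j$ is an equivalence for $j>m_0$.

\emph{Step 2: the comparison map.} Define $\iota_j\colon\cM(v_j)\to\cS(v+j[\cO])$ by $\iota_j(E)=E\oplus A_j$. On $\cE_j$ we have an extension
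\[
0\to\cO(-b_j)\to E\oplus\cO\to\coker s\to0 .
\]
Scaling it to the split one gives a homotopy $\iota_j\sigma_j\simeq\iota_{j-1}\oplus\cO$. We obtain a map
\[
\iota\colon\colim_j\tau\cM(v_j)\longrightarrow\colim_j\tau\cS(v+j[\cO]),
\]
and by Proposition \ref{Kmodel} we must show that it is an equivalence.

\emph{Step 3: a map in the opposite direction.} Let $m\ge m_0$, and let $\cW\subset\cS(v+m[\cO])$ be an open substack of finite type which contains the image of $\iota_m$. For large $j$ put $k=j-m-n$. A general morphism $\varphi_0\colon A_k\to\cO^{k+n}$ is a subbundle, because degeneracy at a given point has codimension $n+1$. Fix one. Apply Step 1 to $\cY=\cW$, to the sheaves $V\oplus\cO^{j-m}$ with $V\in\cW$, and to $\varphi_0$. Their regularity is bounded independently of $j$, so \eqref{cond} holds for large $j$. Taking the cokernel of $\varphi$ then defines a map
\[
\theta_j\colon\tau\cW\to\tau\cM(v_j).
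\]
Scaling the extension of $\coker\varphi$ by $A_j$, we see that
\begin{equation}\label{tri1}
\iota_j\theta_j\simeq\bigl(V\mapsto V\oplus\cO^{j-m}\bigr).
\end{equation}

\emph{Step 4: comparison with the stabilization maps.} We claim that for large $j$
\begin{equation}\label{tri2}
\theta_j\iota_m\simeq\sigma_j\cdots\sigma_{m+1}.
\end{equation}
Let $G\subset\Hom(A_m,A_m\oplus\cO^{j-m})$ be the open set of subbundle embeddings. Looking only at the second component, we see that its complement has codimension at least $j-2m+1-n$. So the projection from $\cY=\cM(v_m)\times G$ to $\cM(v_m)$ is an equivalence after truncation if $j$ is large. For $E\in\cM(v_m)$ and $i\ge m$ put $V_i=E\oplus A_m\oplus\cO^{i-m}$. These sheaves are $a$-regular for $a=a_{m+1}+b_m$. Apply Step 1 to $\cY$, to the sheaves $V_j$, and to the tautological embedding of $A_m$, with $k=m$. The first inequality in \eqref{cond} follows from \eqref{growth}, and the second holds for large $j$. We obtain a stack $\Phi$ with $\tau\Phi\simeq\tau\cM(v_m)$, hence a map $\psi\colon\tau\cM(v_m)\to\tau\cM(v_j)$. Any substack $\Phi'\subset\Phi$ for which $\tau\Phi'\to\tau\cM(v_m)$ is an equivalence defines the same map.

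The stack of Step 3, pulled back along $\iota_m$, is such a substack, by Step 1. Therefore $\theta_j\iota_m\simeq\psi$.

For a second substack, require that $\varphi|_{A_m}$ be the standard inclusion, that $\varphi(A_i)\subset V_i$, and that $E_i:=V_i/A_i$ belong to $\cM(v_i)$ for $m<i\le j$. This is a substack of $\Phi$ because $V_j/A_i=E_i\oplus\cO^{j-i}$. It is obtained from $\cM(v_m)$ by $j-m$ applications of Step 1, with $(k,j)$ replaced by $(i-1,i)$. Each time \eqref{cond} follows from \eqref{growth}, since $a\le a_i+b_{i-1}$. So its truncation is equivalent to $\tau\cM(v_m)$. Moreover $E_i$ is the cokernel of a morphism $\cO(-b_i)\to E_{i-1}\oplus\cO$, so this substack maps compatibly to all the $\cE_i$. Therefore $\sigma_j\cdots\sigma_{m+1}\simeq\psi$, which proves \eqref{tri2}.

\emph{Step 5: conclusion.} Let $P$ be a finite complex. Any map from $P$ to the target of $\iota$, and any homotopy of such maps, factors through some $\tau\cW$ with $m\ge m_0$. By \eqref{tri1} the map $\iota$ is surjective on free homotopy classes of maps from $P$, and by \eqref{tri2} it is injective on them. Take for $P$ a point and the spheres. We find that $\iota$ is bijective on $\pi_0$ and has trivial kernel on each $\pi_i$. It is also surjective on each $\pi_i$, because the components of its target are components of a loop space, so that $\pi_1$ acts trivially on their homotopy groups.
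\end{proof}

\section{Concluding remarks}

Let $\Bbbk=\C$ and consider $\mu$-stable locally free sheaves. The stack $\cM(v_j)$ is then the moduli space of irreducible instantons, with their scalar automorphisms retained. Forgetting the holomorphic structure gives the Atiyah-Jones map $|\cM(v_j)|\to\Map(X,BU(r))$, whose target is the homotopy quotient of the space of all connections by the gauge group. For $1\le i\le2(r-n)$, the $i$-th homotopy group of every component of the target is $K_{\rm top}^{-i}(X)$. Theorem \ref{thmK} identifies the limit of the Atiyah-Jones maps with the natural homomorphism $K_i^\sst(X)\to K^{-i}_{\rm top}(X)$. Known properties of this homomorphism give the following answer to the stable Atiyah-Jones problem.

\begin{corol}\label{AJ}
Let $1\le i\le2(r-n)$, and consider $\alpha_i\colon\colim_j\pi_i|\cM(v_j)|\to K^{-i}_{\rm top}(X)$.
\begin{enumerate}
\item If $X$ is a projective space, a flag manifold $G/P$, or a projective toric manifold, then $\alpha_i$ is an isomorphism.
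\item For every $X$, the corresponding map on homotopy groups with finite coefficients is an isomorphism if $i\ge\max(2,n-1)$.
\item If $X$ has a nonzero holomorphic $(i+2)$-form, then $\alpha_i\otimes\QQ$ is not surjective.
\end{enumerate}
\end{corol}

\begin{proof}
For the varieties in (1), semi-topological and topological K-theory agree \cite{FHW,FW1}. With finite coefficients semi-topological K-theory agrees with algebraic K-theory \cite{FW1}, so (2) is the Quillen-Lichtenbaum theorem, a consequence of \cite{Vo}. For (3), the Chern character of an element of $K^\sst_i(X)$ lifts to morphic cohomology \cite{FW2}. Its component in $H^{i+2}(X,\QQ)$ comes from $L^{i+1}H^{i+2}(X)_\QQ$, and such classes have no part of Hodge type $(i+2,0)$ \cite{FL}.
\end{proof}

Our results describe direct limits, and we do not prove that an individual moduli space has the limiting homotopy groups in some range. In the generality considered here this would be false. On a very general quintic threefold, the group of homologically trivial one-cycles modulo algebraic equivalence has an element of infinite order \cite{Gri}. So $\bK(X)_v$ has infinitely many components, and so has the part of $\cZ^2(X)$ of any given degree. By Theorem \ref{thmK}, in every rank the number of connected components of the Gieseker moduli space of class $v_j$ tends to infinity with $j$. By Theorem \ref{thmU}, the number of connected components of $U_e$ is unbounded as well.

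Finally, Theorem \ref{thmU} concerns the space of all irreducible ideal instantons. For $n\ge3$ these need not be limits of smooth instantons, and when strictly semistable sheaves exist the reducible ideal instantons are left out. We have not determined the limit for the closure of the smooth instantons, nor the contribution of the reducible locus.

\end{document}
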